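# On the graphical calculus for (∞,n)-categories with adjoints

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compare $(\infty,n)$-categories with adjoints with a geometric model, in which morphisms are transverse maps from boxes to a stratified space. We prove that $(\infty,n)$-categories with adjoints embed fully faithfully in sheaves on framed stratified manifolds, and that each of them is recovered as its own category of labelled diagrams. The key input is that coning off a stratified sphere freely adjoins one morphism. This also proves the tangle hypothesis with arbitrary framed conical singularities, in all dimensions and codimensions.

## Introduction

The principal homotopical models of higher categories are known to agree. For $(\infty,2)$-categories the comparison was completed by Gagna, Harpaz and Lanari [GHL]; for general $n$ see [BSP, Lo]. Computations, however, are often made with pictures, in which a $k$-morphism is a stratum of codimension $k$ and adjoints allow strata to bend. Following Joyal and Street [JS], such calculi have been justified in low dimensions, see for example [BMS]. Diagrams in all dimensions are studied in [DD, He].

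Baez and Dolan proposed that the pictures form a model in their own right. A stratified space should have a fundamental $n$-category with duals, made of transverse maps and generated by the strata; see Woolf [Wo]. The expected graphical calculus underlies the systems of fields of Morrison and Walker [MoW] and is discussed in [F+, §5]. We establish it for every $(\infty,n)$-category with adjoints.

Let $\mathcal M_n$ be the site of framed stratified families defined in §2. To a sheaf $F$ on $\mathcal M_n$ we associate the $n$-uple simplicial space $X(F)$ of its sections over subdivided boxes, and the $(\infty,n)$-category with adjoints $\Pi(F)$ that $X(F)$ presents.

**Theorem A** (Theorem 7.1). *The functor $\Pi\colon \mathrm{Sh}(\mathcal M_n)\to \mathrm{Cat}_n^{\mathrm{adj}}$ has a fully faithful right adjoint $\mathcal C\mapsto \mathrm{Lab}_{\mathcal C}$. Moreover, the evaluation map $X(\mathrm{Lab}_{\mathcal C})\to \mathcal C$ is a levelwise equivalence.*

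Sections of $\mathrm{Lab}_{\mathcal C}$ are labellings of strata. A section over a point is an object of $\mathcal C$, and extending a section over a cone point of codimension $k$ amounts to choosing a $k$-morphism. So every labelled diagram has a value, and the space of diagrams with a given value is contractible. We also describe the free objects.

**Theorem B** (Theorem 6.2). *For any system of framed conical singularities, the stratified tangles in $\mathbb R^n$ with those singularities form the $(\infty,n)$-category with adjoints freely generated by one $k$-morphism for each singularity of codimension $k$.*

With one object and one further generator, Theorem B is the framed tangle hypothesis of [BD] in delooped form. In general it is the finite codimension, framed form of the cobordism hypothesis with singularities. Lurie sketched arguments for the tangle hypothesis and for singularities in [Lu, §§4.3–4.4]. Ayala and Francis proved the tangle hypothesis for one-dimensional tangles [AF2], and Grady and Pavlov treat the cobordism hypothesis without singularities [GP2]. Symmetric monoidal statements with singularities are derived from the ordinary cobordism hypothesis in [Ma, St]. We assume no form of either hypothesis.

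Theorem A yields factorization homology with coefficients in any $(\infty,n)$-category with adjoints (Remark 7.3). It is a sheaf-theoretic counterpart of the conjecture from which Ayala and Francis deduce the cobordism hypothesis [AF1]. We do not compare $\mathcal M_n$ with their $\infty$-category of stratified manifolds, and so do not claim their statement verbatim.

The proof restricts the tangent planes of a stratum and shows that the restriction is invisible to categories with adjoints. It suffices to check this for rotations in planes of consecutive coordinates. By induction on $n$, that reduces to one $(\infty,2)$-categorical fact, the theorem of Riehl and Verity on the free adjunction. Our subdivision theorem is in the spirit of the locality theorem of [GP1]. Completeness is used to discard nongeneric slices, as in [AF2], and our twisting argument recalls the compression theorem [RS]. A combinatorial approach to free adjoints is given in [RR].

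After the preliminaries of §1, we define $\mathcal M_n$ and $\Pi$ in §2 and prove a van Kampen theorem in §3. In §4 we state the cone theorem and make three local computations. In §5 we prove invariance under rotations. Theorems B and A are deduced in §6 and §7.

## Notation

Fix $n\ge1$. We identify $\mathbb R^j$ with the span of the first $j$ basis vectors of $\mathbb R^n$, and write $\mathrm{pr}$ for the projection onto it. Put $\pi_j(x)=(x_j,\dots,x_n)$. A *$j$-leaf* is a fibre of $\pi_{j+1}$. A *box* $Q$ is a product of compact, possibly degenerate, intervals, and $Q_j=\pi_jQ$. Let $B$ be the group of upper triangular matrices with positive diagonal; it is a convex set.

For $m\in\mathbb N^n$, let $\Delta[m]$ be the representable $n$-uple simplicial space. We write $1^k=(1,\dots,1,0,\dots,0)$, with $k$ ones, and $\boxtimes$ for the external product. Manifolds are smooth and second countable.

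## 1. Preliminaries

### 1.1. Categories with adjoints

An $(\infty,n)$-category is a complete $n$-fold Segal space. It *has adjoints* if every $j$-morphism with $0<j<n$ has both a left and a right adjoint.

Let $\mathrm{Adj}$ be the free adjunction [SS]. Its four hom-categories are the categories of finite linear orders and monotone maps preserving, respectively, no endpoint, the first, the last, or both. Riehl and Verity prove that, for an $(\infty,2)$-category $Y$, evaluation at either generating arrow identifies $\mathrm{Map}(\mathrm{Adj},Y)$ with the space of left, respectively right, adjoints in $Y$ [RV, §4.4]; see also [Ha]. Hence the categories with adjoints form a reflective subcategory $\mathrm{Cat}_n^{\mathrm{adj}}$ of $n$-uple simplicial spaces. We call the reflector $L$.

**Lemma 1.1.** *The following are $L$-equivalences.*

1. *A map that is a complete Segal equivalence in one variable, for all fixed values of the others.*
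2. *The map $A\boxtimes f$, where $A$ is $r$-uple and $f$ is an $L$-equivalence of $(n-r)$-uple simplicial spaces.*
3. *For $n\ge2$, both generating arrows $\Delta^1\to\mathrm{Adj}$.*

*Proof.* Let $Y\in\mathrm{Cat}_n^{\mathrm{adj}}$. It is a complete Segal space in each variable, whatever the values of the others [JFS, §2]. This gives (1). Fixing its first $r$ indices leaves an object of $\mathrm{Cat}_{n-r}^{\mathrm{adj}}$, which gives (2). For (3), apply the Riehl–Verity theorem to $Y_{\bullet,\bullet,0,\dots,0}$. ∎

**Lemma 1.2.** *Let $K$ be a simplicial space and $U\to K_0$ a map that is surjective on $\pi_0$. Put $K'_q=K_q\times_{K_0^{q+1}}U^{q+1}$. Then $K'\to K$ is a complete Segal equivalence.*

*Proof.* Colimits are universal, so it suffices to treat the base change to a simplex of $K$. This is a fully faithful, surjective map of Segal spaces, and [Re, Theorem 7.7] applies. ∎

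### 1.2. Sheaves on manifolds

For a presheaf $G$ on manifolds, $|G|$ is the realization of its values on the extended simplices. We often omit the bars. We use three standard facts.

- **(S1)** On sheaves of spaces, $|-|$ is left adjoint to the constant sheaf functor. Equivalences of sheaves are detected on the stalks at $0\in\mathbb R^q$, $q\geq 0$. See [ADH].
- **(S2)** A map $G'\to G$ of sheaves of sets is a weak equivalence if every section of $G$, with a given lift near a closed set $A$, is concordant relative to $A$ to a section over which the lift extends [MW, Proposition 2.18].
- **(S3)** Pullbacks along a map with the concordance lifting property are homotopy pullbacks [MW, Appendix A].

By (S2), forgetting a *convex choice* is a weak equivalence. This means a choice that exists locally and can be glued by partitions of unity.

Let $O\mapsto X_O$ be a functor from the open sets of a manifold to $n$-uple simplicial spaces. We call it a *cosheaf* if, for each map $X_\varnothing\to Y$ with $Y\in\mathrm{Cat}_n^{\mathrm{adj}}$, the spaces of extensions to the $X_O$ form a sheaf. It is *locally constant* if all these sheaves are.

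Sheaves on a manifold are hypercomplete. So a cosheaf is locally constant if each point has a neighbourhood $O$ with a basis of open sets $O'$ for which $X_{O'}\to X_O$ is an $L$-equivalence. A locally constant cosheaf sends inclusions that are homotopy equivalences to $L$-equivalences.

## 2. Framed stratified manifolds and their diagrams

### 2.1. The site

We record a stratification by its conormal directions. A *family* is a submersion $N\to P$, and tangent and cotangent bundles are taken along its fibres.

**Definition 2.1.** A *conormal set* is a closed subset $\Lambda\subset\mathbb PT^*N$ that is a countable union of sets $\mathbb PT^*_SN|_A$. Here $S\subset N$ is a submanifold submersive over $P$, and $A\subset S$ is any subset.

A linear map into $T_xN$ is *transverse* if no covector of $\Lambda_x$ vanishes on its image. A *framing* is a continuous choice of transverse maps $\varphi_x\colon\mathbb R^n\to T_xN$. We call $(N,\Lambda,\varphi)$ a *framed stratified family*. It is *absolute* if $P$ is a point.

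For a Whitney stratification, the union of the conormal bundles of the strata is a conormal set, and transversality has its usual meaning. The subsets $A$ allow strata to collide in families.

**Definition 2.2.** A morphism $(N,\Lambda,\varphi)\to(N',\Lambda',\varphi')$ consists of:

- a smooth map of families $f$, with $df$ transverse and $f^*\Lambda'\subset\Lambda$;
- a continuous choice of Moore paths $\gamma_x$ from $df\circ\varphi_x$ to $\varphi'_{f(x)}$ through transverse maps.

The composite of $(f,\gamma)$ and $(f',\gamma')$ is $f'f$, with the path $df'\circ\gamma$ followed by $\gamma'\circ f$. Covers of $N$ by open subfamilies make this category a site $\mathcal M_n$.

If $f$ is perturbed slightly, or precomposed with an isotopy, then $\gamma$ can be carried along by adding the paths traced by its endpoints. We give these paths length zero wherever nothing moves, and usually leave this step implicit.

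### 2.2. Grids

Give an open set $U\subset P\times\mathbb R^n$ its standard framing. For a conormal set $\Lambda$ on $U$, let $Z_j\subset U$ be the set of points where some covector of $\Lambda$ vanishes on $\mathbb R^{j-1}$. These are closed sets $Z_1\supset Z_2\supset\cdots$. For a single submanifold, $Z_j$ is the set where $\pi_j$ fails to be a submersion on it.

A *grid* of shape $m$ over $P$ consists of smooth functions $c^j_0\le\dots\le c^j_{m_j}$ on $P$, for $1\le j\le n$. Its box is $Q=\prod_j[c^j_0,c^j_{m_j}]$, and its *$x_j$-cuts* are the sets $Q\cap\{x_j=c^j_a\}$. It is *admissible* if every $x_j$-cut misses $Z_j$. This is the condition used for bordism categories in [Lu, §2.2].

**Definition 2.3.** For a presheaf of spaces $F$ on $\mathcal M_n$, put
$$X(F)_m=\Big|\,P\mapsto\coprod_{\text{grids of shape }m}\ \operatorname*{colim}_{(U,\Lambda)}F(U,\Lambda)\Big|,\qquad \Pi(F)=LX(F).$$
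Here $U$ runs over neighbourhoods of the box, and $\Lambda$ over conormal sets for which the grid is admissible. The colimit is filtered, by shrinking $U$ and enlarging $\Lambda$. Simplicial operators omit or repeat cuts.

The functor $X$ preserves colimits, and its right adjoint is $\mathrm{Lab}_Y(N)=\mathrm{Map}(X(N),Y)$. For a representable $N$, the space $X(N)_m$ is the realization of a sheaf of sets. Its sections are admissible grids together with the germ along the box of a *diagram* $(f,\gamma)$, that is, of a morphism to $N$.

**Lemma 2.4.** *Fixing the cuts in any chosen directions at $0,1,\dots,m_j$ does not change the homotopy type of $X(F)_m$.*

*Proof.* Both constructions preserve colimits, so we may take $F=N$. Admissibility is open, so the cuts can be made distinct. They can then be moved by diffeomorphisms of the coordinate axes. ∎

**Lemma 2.5.** *Let $N$ be absolute and fix all cuts. Restriction of diagrams to their germs along any set of $x_j$-cuts has the concordance lifting property.*

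*Proof.* Let $f_\tau$ be a concordance of germs along a cut. Choose a bump function $\beta(x_j)$, depending on the parameter, that equals $1$ near the cut and is supported in a thin collar. In the collar put $\tilde f_\tau(x)=f_{\tau\beta(x_j)}(x)$.

The restrictions of this map to $(j-1)$-leaves are restrictions of the given maps. So they are transverse, $Z_j$ misses the collar, and all cuts remain admissible. The derivatives of $\tilde f_\tau$ and $f_{\tau\beta}$ agree on $\mathbb R^{j-1}$, so the segment between them is transverse. Prefix this segment to $\gamma$, with length $|\tau\beta'|$. ∎

**Proposition 2.6.** *If $N$ is absolute, $X(N)$ is an $n$-fold Segal space with adjoints. Hence $\Pi(N)$ is its completion.*

*Proof.* Diagrams glue along cuts, so the Segal conditions follow from Lemma 2.5 and (S3). If $m_j=0$, the box misses $Z_j$ and can be shrunk to a point in all later directions. This gives the constancy conditions.

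Adjoints come from the usual bending. Represent an $i$-morphism, $i<n$, by a diagram on $\mathbb R^i$ that is independent of $x_i$ for $|x_i|\ge1$. Precompose it with $(x_1,\dots,x_{i-1},\Phi)$, where $\Phi=c(\pm x_{i+1}-h(x_i))$ and $c\gg0$, using the linear path from $d\Phi$ to $dx_i$. Functions $h$ with one maximum or one minimum give a unit and a counit. Straightening a zigzag in $h$ gives the triangle identities. The two signs give the two adjoints. ∎

## 3. The van Kampen theorem

In this section we show that small boxes suffice to present $\Pi(N)$. We write $X$ for $X(N)$ or for one of the variants used in §§4–5. In those variants, diagrams carry further local data that can follow small perturbations, and $Z_j$ may be enlarged by a closed jet condition of codimension at least $j$.

Call a set *$j$-sparse* if every linear form maps its intersection with every $j$-leaf, over every parameter, to a null set.

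**Lemma 3.1.** *Let $\Sigma$ be a closed set of fibrewise jets. Suppose it is covered by countably many smooth images of manifolds whose dimension is at least $j$ less than that of the jet space. For generic $f$, the set $Z$ where the jet of $f$ lies in $\Sigma$ is $j$-sparse.*

*Proof.* The $r$-tuples of distinct points in a common $j$-leaf form a manifold of dimension $\dim P+n-j+rj$. By multijet transversality [GG, Chapter II], the tuples lying in $Z$ are covered by countably many manifolds of dimension at most $\dim P+n-j$. Take $r$ larger than this number. If $A$ is the image of one leaf of $Z$ under a linear form, then $A^r$ is null off the diagonals. So $A$ is null. ∎

The lemma applies to $Z_j$. Indeed, projective conormal bundles have dimension one less than $N$, and vanishing on $\mathbb R^{j-1}$ imposes $j-1$ conditions. Call a diagram *tame* if each $Z_j$ is $j$-sparse near the box.

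A subobject of $X$ is *open* if it is defined by a fibrewise condition that is stable under small perturbations. By Lemma 3.1 and (S2), the tame part of an open subobject is levelwise equivalent to the whole.

Fix $1\le l\le n$ and consider germs at $0\in\mathbb R^q$ of sections of $X$. A *subgrid* of such a germ is an admissible grid on the same diagram, with the same cuts in directions $<l$, whose box at $0$ lies in the original box $Q$ at $0$. A subobject is *$l$-hereditary* if it is closed under passing to subgrids. It is then also closed under slightly enlarging a box in directions $\geq l$, as one sees by treating the enlargement as an extra parameter.

**Theorem 3.2.** *Let $X'\subset X''$ be $l$-hereditary. For a germ in $X''$, call the $j$-leaf over $t\in Q_{j+1}$ covered if $X'$ contains all subgrids $Q'$ with $Q'_{j+1}$ sufficiently near $t$. Suppose that, for every germ in $X''$:*

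1. *every $(l-1)$-leaf is covered;*
2. *for $j\ge l$, every $j$-leaf is covered or meets $Z_j\cap Q$ in a set on which $x_j$ has null image.*

*Then $X'\to X''$ is an $L$-equivalence. If both subobjects are open, (2) may be omitted.*

*Proof.* The last assertion follows by passing to tame parts.

**Step 1.** Put $X^{l-1}=X'$. Let $X^j$ consist of the germs in $X''$ that can be divided by admissible $x_j$-cuts into slabs lying in $X^{j-1}$. These are $l$-hereditary subobjects.

We claim that, for each $t\in Q_{j+1}$, all subgrids with $Q'_{j+1}$ near $t$ lie in $X^j$. This is clear for covered leaves, and hence for $j=l-1$. Otherwise, apply the claim for $j-1$ at every point of the compact segment of $Q_j$ over $t$. By (2), we can choose $x_j$-cuts that are finer than a Lebesgue number of the resulting cover and miss $Z_j$ over $t$. They remain admissible near $t$, which proves the claim. Thus $X^n=X''$.

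**Step 2.** By Lemma 1.1(1), it remains to show that $X^{j-1}\to X^j$ is a Segal equivalence in direction $j$, with the other indices fixed.

This can be checked on stalks. Stalk functors and their right adjoints preserve Segal objects, so taking stalks commutes with Segal localization. Realization preserves Segal equivalences because its right adjoint preserves Segal objects.

Let $K'\subset K$ be the stalks. For a simplex $\sigma$ of $K$, let $I_\sigma$ be the poset of germs of admissible $x_j$-cuts between its first and last cut. There are maps
$$\Delta^{\dim\sigma}\to\mathrm N(I_\sigma)\to K,$$
natural in $\sigma$. By universality of colimits, $K'\to K$ is a retract of the homotopy colimit of its base changes to the $\mathrm N(I_\sigma)$. So we may take $K=\mathrm N(I_\sigma)$.

**Step 3.** Any finite subset of $I_\sigma$ can be enlarged to a finite set $I$ containing the two extreme cuts and constant cuts $c_1<\dots<c_r$ that divide the box into slabs in $X^{j-1}$. We may arrange that no other element of $I$ has value $c_a$ at $0$. Then each $c_a$ is comparable with every element of $I$. By taking filtered colimits, we may assume $K=\mathrm N(I)$.

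Let $K^0\subset K'$ consist of the chains with no $c_a$ strictly between their ends. Let $J\subset I$ be the set of elements whose values lie in a given interval. Then $K^0\cap\mathrm N(J)\to\mathrm N(J)$ is inner anodyne, by repeated use of the inner anodyne maps
$$(A\star\Delta^0)\cup(\Delta^0\star A')\to A\star\Delta^0\star A'.$$
The sets $\mathrm N(J)$ are closed under intersection, and both $K$ and $K'$ are finite unions of them. Hence $K^0\to K'$ and $K^0\to K$ are Segal equivalences, and so is $K'\to K$. ∎

**Corollary 3.3.** *The functor $\Pi$ satisfies descent for open covers. It therefore induces a left adjoint $\mathrm{Sh}(\mathcal M_n)\to\mathrm{Cat}_n^{\mathrm{adj}}$, with right adjoint $\mathrm{Lab}$.*

*Proof.* For a cover $\{N_\alpha\}$, apply Theorem 3.2 with $l=1$ to $\bigcup X(N_\alpha)\subset X(N)$. By (S1), the union realizes to the colimit of the Čech diagram. ∎

The same proof applies to a cover of any open pointwise condition on the jets and local data of a diagram. We refer to all these statements as *descent*.

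## 4. Cones and regions

Let $1\le k\le n$, and choose a conormal set on $S^{k-1}$. Its *cone* is the conormal set $\Lambda$ on $\mathbb R^k$ consisting of its radial pullback and the whole fibre over $0$. We frame $\mathbb R^k$ by $\mathrm{pr}$.

Let $K_j\subset\mathbb R^k$ be the closed cone of points where some covector of $\Lambda$ vanishes on $\mathbb R^{j-1}$. After an arbitrarily small rotation we may assume that
$$K_j\cap\mathbb R^j=\{0\}\qquad(1\le j\le k).\tag{4.1}$$
Indeed, a failure gives a unit vector $u$, a covector $\lambda\in\Lambda_u$ and an index $l$ with $u\in\mathbb R^l\subset\ker\lambda$. This imposes $k-1$ conditions on the rotation, while the pairs $(u,\lambda)$ have dimension at most $k-2$.

A box $Q\subset\mathbb R^k$ is *fitted* if it contains $0$ and, for each $j$, the coordinate $x_j$ maps $K_j\cap(\mathbb R^j\times Q_{j+1})$ into the interior of the $j$-th side. These sets are compact by (4.1), so a fitted box is obtained by choosing the sides in decreasing order of $j$. It defines a map $\Delta[1^k]\to X(\mathbb R^k)$ whose boundary lies in $X(\mathbb R^k\setminus0)$.

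**Theorem 4.1** (Cone theorem). *The map*
$$X(\mathbb R^k\setminus0)\amalg_{\partial\Delta[1^k]}\Delta[1^k]\longrightarrow X(\mathbb R^k)$$
*is an $L$-equivalence.*

The proof is completed in §6. Here we make the local computations that it needs.

### 4.1. Structures on the deepest stratum

For a diagram $(p,\gamma)$ in $\mathbb R^k$, the set $W=p^{-1}(0)$ is a submanifold of codimension $k$. Put $\mathrm{Gr}=\mathrm{Gr}_{n-k}(\mathbb R^n)$, and let $\mathrm{Epi}$ be the space of surjections $\mathbb R^n\to\mathbb R^k$. Let $\mathcal P$ be the contractible space of Moore paths in $\mathrm{Epi}$ ending at $\mathrm{pr}$. Taking the kernel of the starting point gives a fibration $\mathcal P\to\mathrm{Gr}$.

**Definition 4.2.** A *structure* is a submersion $E\to\mathrm{Gr}$ with a continuous map $\varepsilon\colon E\to\mathcal P$ over $\mathrm{Gr}$. A section of $X_E$ is a section of $X(\mathbb R^k)$ together with a continuous lift $e\colon W\to E$ of the Gauss map and a homotopy $\eta$ over $\mathrm{Gr}$ from $\gamma|_W$ to $\varepsilon e$.

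Thus $X_\varnothing=X(\mathbb R^k\setminus0)$. The homotopy $\eta$ can follow any deformation of the other data. In particular, $X_E$ is invariant up to levelwise equivalence under homotopies of $\varepsilon$ over $\mathrm{Gr}$, and under fibrewise homotopy equivalences of $E$. We map $B\times E$ to $\mathrm{Gr}$ using the action of $B$, and extend $\varepsilon$ by homotopy lifting.

Let $\mathrm{Gr}^\circ$ be the open set of planes that meet $\mathbb R^{k-1}$ trivially. Write $z=(x_1,\dots,x_{k-1})$. Such a plane has equations $z=A$, $\xi=0$, where $A$ and $\xi$ are linear in $x_k,\dots,x_n$.

In any dimension, a *star* is a set of covectors of the form
$$\Omega_j^\pm=\{\xi:\ \xi_l\neq0\text{ for some }l<j,\ \text{ or }\ \pm\xi_j>0\}.$$
An open convex cone $\Gamma\subset\{\pm\xi_j>0\}$ is *small* if it contains a covector with $\xi_l=0$ for all $l<j$. Its saturation under the positive triangular group is then $\Omega_j^\pm$.

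A *small* open set $V\subset\mathrm{Gr}^\circ$ is given by requiring $\xi$ to lie in a small cone $\Gamma$ and $A$, written without $x_j$, to lie in a convex open set. These sets form a basis. The *star of $V$* is the saturation of $\Gamma$.

### 4.2. Regions

A *region* is a set $D=\{\Phi\le0\}$, where $0$ is a regular value of $\Phi$. Let $H(\Omega)$ be the multisimplicial sheaf of germs of regions along boxes, with outward conormals in $\Omega$ and with a grid admissible for $\partial D$. Thus $H(\varnothing)$ is equivalent to two points, the empty and the full region.

Suppose $k=1$ and $V$ is small with star $\Omega$, the sign of $\Gamma$ being that determined by $\varepsilon$. Then $p\mapsto\{p\le0\}$ gives a levelwise equivalence
$$X_{B\times V}\simeq H(\Omega).\tag{4.2}$$
Indeed, $p$ is a convex choice. So is $e$, which amounts to choosing $b\in B$ with $\xi\circ b\in\Gamma$. The pair $(\gamma|_W,\eta)$ is a contractible choice, and $\gamma$ is unconstrained off $W$. The equivalence persists if we impose conditions on the jets of $W$.

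**Lemma 4.3.** *We have $H(\Omega_1^\pm)\simeq\Delta^1$. For $n\ge2$ and all signs, $H(\Omega_1^{\pm})\to H(\Omega_2^{\pm})$ is an $L$-equivalence.*

*Proof.* For $\Omega_1^\pm$ the set $Z_2$ is empty, so we can shrink the box to a point in directions $\ge2$. The region becomes a half-line, and only the position of its endpoint among the cuts matters. This gives $\Delta^1$.

Put $\Gamma=\{\xi_2>0\}$; the other sign is symmetric. The same argument gives $H(\Gamma\cap\Omega_1^\pm)\simeq\Delta^1$. Since $\Omega_2^+=\Gamma\cup\Omega_1^+\cup\Omega_1^-$, descent shows that $H(\Gamma)\to H(\Omega_2^+)$ is an $L$-equivalence.

To compute $H(\Gamma)$, shrink the box in directions $\ge3$ and make the cuts distinct. Then $D=\{x_2\le h(x_1)\}$. The $x_2$-cuts $w_0<\dots<w_q$ are regular values of $h$, and each $x_1$-cut lies entirely inside or outside $D$.

Between two consecutive $x_1$-cuts, the components of the nested sets $\{h\ge w_a\}$ form a chain of monotone maps of finite linear orders. These maps preserve an endpoint when the corresponding cut lies in $D$. This defines a map to the nerve of $\mathrm{Adj}$ with its $2$-cells reversed, which is isomorphic to $\mathrm{Adj}$. Over a given simplex, the endpoints of the components are a convex choice, and after them so is $h$.

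Hence $H(\Gamma)\simeq\mathrm{Adj}$, and the two copies of $\Delta^1$ are the generating arrows. Apply Lemma 1.1(3). ∎

We say that a map $X'\to X''$ is *built on* $H(\Omega)$ if, up to $L$-equivalence under $X'$, it is a pushout of
$$\big(\partial\Delta[1^r]\boxtimes H(\Omega)\big)\cup\big(\Delta[1^r]\boxtimes H(\varnothing)\big)\longrightarrow\Delta[1^r]\boxtimes H(\Omega),$$
where $H(\Omega)$ is formed in the last $n-r$ coordinates.

Let $\Omega=\Omega_j^\pm$ with $j\ge2$. A *fold* of a region is a boundary point with $\xi_1=0$ and $\partial_1^2\Phi\ne0$. Its sign is the sign of $\partial_1^2\Phi$. Let $H^+(\Omega)\subset H(\Omega)$ consist of the regions for which every boundary point with $\xi_1=0$ is a positive fold. Define $H^-(\Omega)$ similarly.

**Lemma 4.4.** *Each map $H(\{\xi_1\ne0\})\to H^\pm(\Omega)$ is built on $H(\Omega\cap\{\xi_1=0\})$ with $r=1$, naturally in $\Omega$.*

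*Proof.* By passing to complements, we may assume the folds are positive. Define $X_2\subset X_1\subset H^+(\Omega)$ as follows. Both contain all diagrams with no fold in the box.

- For the other diagrams in $X_1$, each $1$-leaf meets $\partial D\cap Q$ at most twice, counted with multiplicity.
- For the other diagrams in $X_2$, the region lies strictly between two consecutive $x_1$-cuts and has the form
$$D=\{x:\ \pi_2x\in D',\ (x_1-a(\pi_2x))^2\le q(\pi_2x)\}.\tag{4.3}$$
Here $D'$ is a region, $a$ and $q$ are smooth on $D'$, and $q\ge0$ is a defining function for $\partial D'$.

By the preparation theorem [GG, Chapter IV], (4.3) holds near every fold, smoothly in parameters. Both subobjects are open. Theorem 3.2 applies to $X_1\subset H^+(\Omega)$ with $l=1$. It applies to $X_2\subset X_1$ with $l=2$, since a $1$-leaf through a fold meets $\partial D\cap Q$ nowhere else.

Let $M$ parametrize a section $D'$ of $H(\Omega\cap\{\xi_1=0\})$, functions $a$ and $q$, and a nondegenerate $x_1$-interval containing (4.3) in its interior. These are successive convex choices, so $M\simeq H(\Omega\cap\{\xi_1=0\})$. Let $\partial M$ be the part where $\partial D'$ is empty. There is a map $\Delta^1\boxtimes M\to X_2$, and it sends $\partial\Delta^1\boxtimes M$ and $\Delta^1\boxtimes\partial M$ to diagrams without folds.

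Admissibility makes the fold locus transverse to the faces of the box. So the diagrams with a fold form a summand of $X_2$ in each degree. Push the $x_1$-cuts on either side of $D$ to the outer faces. This deforms the summand onto the degenerate copies of $M\setminus\partial M$, one for each surjection $[m_1]\to[1]$. The required square is therefore a levelwise homotopy pushout. ∎

### 4.3. Reduction to codimension one

**Lemma 4.5.** *Let $V\subset\mathrm{Gr}^\circ$ be small. For a suitable sign of its star $\Omega$, the map $X_\varnothing\to X_{B\times V}$ is built on $H(\Omega)$ with $r=k-1$. This is natural for small subsets of $V$.*

*Proof.* Let $\mathcal A$ be the affine space of linear maps $\mathbb R^n\to\mathbb R^k$ that restrict to the inclusion on $\mathbb R^{k-1}$. Since $K_k=\{0\}$, they are all transverse at every $u\ne0$. For a plane with a chosen sign of $\xi$, put $\nu=(dz-A,\xi)\in\mathcal A$, where $|\xi|=1$ and $A$ vanishes on $(\ker\xi)^\perp$.

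**Step 1.** We may assume that the paths $\varepsilon$ start at $\nu$ and stay in $\mathcal A$. As $B\times V$ is contractible, it suffices to arrange this at one point. For $k=n$ we use that $\mathcal P$ is connected. For $k<n$, one of the two signs of $\xi$ allows us to move the starting point to $\nu$. Up to homotopy, $\mathcal A\cap\mathrm{Epi}\to\mathrm{Epi}$ is the fibre inclusion of the Stiefel fibration
$$S^{n-k}\to V_k(\mathbb R^n)\to V_{k-1}(\mathbb R^n).$$
The base is simply connected, so the path can be moved into $\mathcal A$.

**Step 2.** Call a diagram *normal* on an open set if, on that set,
$$p=(z-\zeta,\Phi)\quad\text{with }\zeta\text{ and }\Phi\text{ locally independent of }z,$$
the paths $\gamma$ lie in $\mathcal A$, and $\eta$ is constant. Where a diagram is normal,
$$Z_j=p^{-1}(K_j)\quad(j\le k),\qquad Z_j\subset W\quad(j\ge k).\tag{4.4}$$

Let $X_1\subset X_{B\times V}$ be the open subobject on which $\pi_k$ embeds $W\cap Q$. The inclusion is an $L$-equivalence by Theorem 3.2. Let $X_2\subset X_1$ consist of the diagrams that are normal near $W$ and satisfy the tameness condition on all leaves meeting $W$, in a slightly larger box.

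We use (S2) to show that $X_2\to X_1$ is a levelwise equivalence. Given a family in $X_1$, perform the following deformations. Each can be kept constant near a closed set of parameters around which the family already lies in $X_2$.

First perturb so that $W$ is tame. After this, $W$ does not move.

The starting points of the paths in $\eta$ have the form $g_s\circ dp$, where $g_s\colon W\to GL_k$ and $g_0=1$. We may take $g_s$ smooth, and extend it to a tubular neighbourhood. Put
$$p_s=g_{s\beta(|p|)}\cdot p.$$
Here $\beta$ is a cutoff equal to $1$ near $0$, with small support and with $r\beta'(r)$ uniformly small. On the support, $dp_s$ is close to an invertible matrix times $dp$. So $p_s$ is a submersion there. It is also a submersion on $(j-1)$-leaves near the points where an $x_j$-cut meets $W$, so all cuts remain admissible. Near $W$ the paths $\gamma$ lie in $\mathrm{Epi}$, and they can be deformed along with $p_s$, following $\eta$ on $W$. This makes $\eta$ constant and $dp|_W=\nu$.

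Now $p$ has the same $1$-jet along $W$ as a map $(z-\zeta,\Phi)$. Interpolate between the two in a thin neighbourhood of $W$, and then project $\gamma$ to $\mathcal A$ near $W$. These changes are $C^1$-small and $C^0$-small respectively.

Finally, perturb $p$ generically outside a still thinner closed neighbourhood of $W$. Inside that neighbourhood, tameness for $j\ge k$ follows from (4.4). For $j<k$, a $j$-leaf through $x\in W$ meets the neighbourhood only near $x$, because $\pi_k$ embeds $W$. There it meets $Z_j$ only at $x$, by (4.1) and (4.4). The family now lies in $X_2$.

**Step 3.** Define $X_4\subset X_3\subset X_2$. Both contain all diagrams with $W\cap Q=\varnothing$. The other diagrams in $X_3$ are normal near all of $Q$. For these we extend $p$ to all values of $z$ by its formula, and put
$$\tilde Z_j=p^{-1}(K_j)\cap(\mathbb R^j\times Q_{j+1})\qquad(j<k).$$
These sets are compact by (4.1). In $X_4$ we require that each $\tilde Z_j$ lie strictly between two consecutive $x_j$-cuts.

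Theorem 3.2 applies to $X_3\subset X_2$ with $l=1$, since leaves missing $W$ are covered.

It applies to $X_4\subset X_3$ with $l=k$. Indeed, the part of $\tilde Z_j$ in the $(k-1)$-leaf through $x\in W\cap Q$ is star-shaped about $x$. Inside $Q$ it misses all cuts in directions $\le j$. It therefore lies in $Q$, between two consecutive $x_j$-cuts. The same holds in nearby leaves by compactness.

**Step 4.** Let $M$ parametrize the following data, in order:

- a tame section $D$ of $H(\Omega)$;
- a map $\zeta\colon\partial D\to\mathbb R^{k-1}$, with graph $W$;
- a lift $e\colon W\to B\times V$;
- an extension of $\zeta$, and a defining function $\Phi$ for $D$, with $dp|_W=\nu$;
- nondegenerate intervals for $x_{k-1},\dots,x_1$, the $j$-th containing $x_j(\tilde Z_j)$ in its interior;
- paths $\gamma$ in $\mathcal A$ extending $\varepsilon e$.

To choose $e=(b,T)$, first choose the lower diagonal block of $b$, then $T$, then the first $k-1$ rows of $b$. These are convex choices. The last item is a contractible choice, and the remaining items after $D$ are convex. Hence $M\simeq H(\Omega)$.

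By (4.4) there is a map $\Delta[1^{k-1}]\boxtimes M\to X_4$. The diagrams with $W\cap Q\ne\varnothing$ form a summand of $X_4$ in each degree. Push the $x_j$-cuts on either side of $\tilde Z_j$ to the outer faces, for each $j<k$. As in Lemma 4.4, this exhibits the required levelwise pushout. ∎

## 5. The rotation lemma

This section proves the following theorem.

**Theorem 5.1.** *For every cone and every structure $E$, the cosheaf $O\mapsto X_{B\times O}$ on $E$ is locally constant.*

By (4.2), applied to nested small sets, the theorem implies:

$(\ast_n)$ *In dimension $n$, every inclusion of stars induces an $L$-equivalence $H(\Omega')\to H(\Omega)$.*

We argue by induction on $n$, and assume $(\ast_m)$ for $m<n$. Let $R_i(\theta)$ be rotation in the $(x_i,x_{i+1})$-plane. Map $\mathbb R\times E$ to $\mathrm{Gr}$ by letting $\theta$ act as $R_i(\theta)$, and extend $\varepsilon$.

**Lemma 5.2** (Rotation lemma). *Let $J\subset J'$ be nonempty open intervals of length less than $2\pi$. Then $X_{B\times J\times E}\to X_{B\times J'\times E}$ is an $L$-equivalence.*

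*Proof.* We distinguish two open sets of $2$-jets of $W$. The set $U_{\rm reg}$ consists of the jets transverse to $\mathbb R^{i-1}$. The set $U$ is given by the table.

| Case | Range | $U$ |
|---|---|---|
| (a) | $i<k$ | empty |
| (b) | $2\le k\le i$ | tangent plane in $\mathrm{Gr}^\circ$ |
| (c) | $k=1<i$ | $\partial_1p\ne0$ or $\partial_1^2p\ne0$ |
| (d) | $k=i=1$ | $(\partial_1p,\partial_2p)\ne0$ |

Let $S\subset W\cap Z_i$ be the set of points whose jet lies in neither set. It is defined by a condition of codimension at least $i+1$ on the jets of $p$. This is immediate except in case (b). There the tangent plane lies in a hyperplane containing $\mathbb R^{i-1}$, which together with $p=0$ has codimension $i$. Within that hyperplane, meeting $\mathbb R^{k-1}$ nontrivially is one further condition.

Call a diffeomorphism $\chi$ *elementary* if it changes only one of $x_i,x_{i+1}$, replacing it by a function of $x_i,\dots,x_n$ with positive derivative in that variable. Elementary diffeomorphisms preserve $U_{\rm reg}$, $U$, $S$, and every $Z_j$ with $j\ne i+1$.

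**Step 1: we may require the $x_{i+1}$-cuts to miss $S$.** Let $X^S\subset X$ be the resulting subobject, for either of the two structures in the statement.

Lemmas 2.4 and 2.5 hold for these structures because they are $B$-equivariant. In Lemma 2.5, the old and new tangent planes of $W$ are transverse to $\mathbb R^{j-1}$ and have the same intersection with it. We transport $e$ by the element of $1+\mathrm{Hom}(\mathbb R^n/\mathbb R^{j-1},\mathbb R^{j-1})\subset B$ nearest to $1$ that carries the old plane to the new one.

Fix the other indices, and let $K^S\subset K$ be the simplicial spaces in direction $i+1$. By (S3),
$$K^S_q\simeq K_q\times_{K_0^{q+1}}(K^S_0)^{q+1}.$$
The map $K_0^S\to K_0$ is surjective on $\pi_0$: shrink the box in directions $>i+1$, perturb so that $S$ is $(i+1)$-sparse, and move the cut slightly. Lemmas 1.2 and 1.1(1) show that $X^S\to X$ is an $L$-equivalence.

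**Step 2: twisting near $S$.** Write the lift as $(g,e)$, with $g\in B\cdot R_i(J')$. Let $\bar g\in GL_2^+$ be the diagonal block of $g$ in positions $i,i+1$. In the group $B\cdot R_i(\mathbb R)$, the set $B\cdot R_i(J)$ is the preimage of a contractible open set $G_J\subset GL_2^+$.

For open $G\subset G_{J'}$, let $X^S(G)$ be defined by requiring $\bar g\in G$ on $W$. An elementary diffeomorphism acts on lifts by $g\mapsto d\chi\circ g$.

Call $G$ *basic* if it is a product of nonempty convex open sets of first and second rows. An inclusion of basic sets is a composite of two inclusions, each changing only one row. Fix such an inclusion $G\subset G'$. Let $w\in\{x_i,x_{i+1}\}$ correspond to the row that changes, and let $u$ be the other coordinate. For a covector $a=s\,du+\lambda\,dw$ with $\lambda>0$, let $a\cdot\bar g$ be obtained by replacing the $w$-row of $\bar g$ with $a\circ\bar g$. This is affine in $a$.

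Let $X_1\subset X^S(G')$ be defined by $\bar g\in G$ on $S$. We claim that this inclusion is an $L$-equivalence.

Let $X_2\supset X_1$ consist of the diagrams such that, for each $t\in Q_i$, some $a$ satisfies
$$a\cdot\bar g\in G'\text{ on }W\cap Q\cap\pi_i^{-1}(t),\qquad a\cdot\bar g\in G\text{ on }S\cap Q\cap\pi_i^{-1}(t).\tag{5.1}$$
This subobject is open and $1$-hereditary. It contains all sufficiently small boxes, because any one matrix of $G'$ is moved into $G$ by some $a$. So $X_2\to X^S(G')$ is an $L$-equivalence by Theorem 3.2.

We show that $X_1\to X_2$ is a levelwise equivalence. Take a family in $X_2$ that lies in $X_1$ near a closed set $A$ of parameters. Perturb it to be tame outside a smaller neighbourhood of $A$. Fix such a parameter and a point of $Q_{i+2}$.

The image $C$ of the corresponding part of $S$ in the $(u,w)$-plane is compact and misses the cuts. It has null image under every linear form, so it is totally disconnected. Divide it into finitely many compact pieces $C_r$ with disjoint small neighbourhoods missing the cuts, so that one covector $a_r$ satisfies (5.1) over the whole $r$-th neighbourhood.

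Let $\ell_r$ be the linear form with differential $a_r-dw$. Choose a bump function $\beta_r$ supported in the $r$-th neighbourhood and equal to $1$ near $C_r$. Since $\ell_r(C_r)$ is compact and null, there is a smooth function $\rho_r$ with $0\le\rho_r'\le1$, with $\rho'_r=1$ near $\ell_r(C_r)$, and with $|\rho_r|$ as small as we wish. Put
$$h=w+\sum_r\beta_r\cdot(\rho_r\circ\ell_r).$$
On the $r$-th neighbourhood, $dh$ is arbitrarily close to the segment from $dw$ to $a_r$, and it equals $a_r$ on $C_r$. Hence:

- $\partial_wh>0$, and $h=w$ near the $u$- and $w$-cuts and outside their rectangle;
- $dh\cdot\bar g\in G'$ on $W\cap Q$, and $dh\cdot\bar g\in G$ on $S\cap Q$.

Here $dh$ is the derivative in the variables $u,w$ only. These conditions are convex in $h$, and they persist for nearby parameters and nearby points of $Q_{i+2}$. A partition of unity in those variables gives a global $h$, equal to $w$ near $A$.

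The elementary isotopy $w\mapsto(1-\tau)w+\tau h$ preserves the box and the admissibility of all cuts. It stays in $X_2$, since the existence of $a$ in (5.1) is invariant under elementary diffeomorphisms. It ends in $X_1$. By (S2), the claim follows.

Now write $X(G;U')$ for the subobject of $X^S(G)$ in which all jets of $W$ lie in $U'$, and put $X^g(G)=X(G;U\cup U_{\rm reg})$. By descent, the claim says that the cosheaf
$$G\longmapsto X^S(G)\amalg_{X^g(G)}X^g(G_{J'})$$
inverts inclusions of basic sets. It is therefore locally constant, and inverts $G_J\subset G_{J'}$. It remains to show that $X^g(G_J)\to X^g(G_{J'})$ is an $L$-equivalence.

**Step 3: regular points.** Let $U'\subset U_{\rm reg}$ be open and invariant under elementary diffeomorphisms. We show that $G\mapsto X(G;U')$ is locally constant.

By descent, $X(G;U')$ is covered by $X_\varnothing$ and the open subobject $X^r(G)$ on which $Z_i\cap Q=\varnothing$. Their intersection does not depend on $G$. So it suffices to treat $X^r(G)\to X^r(G')$, for $G\subset G'$ as in Step 2.

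By Theorem 3.2, we may replace the target by the subobject on which some $a$ satisfies $a\cdot\bar g\in G$ on all of $W\cap Q$. On both sides, shrink $Q_i$ to a point. The covector $a$ is a convex choice. Apply the affine elementary maps centred at that point whose $w$-rows are $(1-\tau)dw+\tau a$. They fix the box and deform the diagram into $X^r(G)$. So (S2) applies.

By descent, and this step for $U_{\rm reg}$ and $U\cap U_{\rm reg}$, we are left with the map $X(G_J;U)\to X(G_{J'};U)$.

**Step 4: the remaining points.** In case (a) there is nothing to prove.

In cases (b) and (d), $U$ is an open subset of $\mathrm{Gr}$ invariant under $B$ and $R_i$. Every structure over $U$ is locally a product $V\times\mathbb R^q$ with $V$ small. The cosheaf $O\mapsto X_{B\times O}$ on such a structure is locally constant. In case (b) this follows from Lemma 4.5, Lemma 1.1(2) and $(\ast_{n-k+1})$. In case (d) it follows from (4.2) and Lemma 4.3. Now apply this to the homotopy equivalence $J\times E|_U\subset J'\times E|_U$.

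In case (c), let $E^0\subset E$ be the preimage of $\{\xi_1=0\}$. For an open set $O\subset J'\times E^0\times\{\pm\}$, let $X[O]\subset X(G_{J'};U)$ consist of the diagrams whose folds have lift and sign in $B\times O$. This is a cosheaf.

Suppose $O$ is cut out by a chart $V\times\mathbb R^q$ and one sign. By descent and (4.2), $X[\varnothing]\to X[O]$ is a pushout of the map in Lemma 4.4. So the cosheaf is locally constant, by Lemma 1.1(2) and $(\ast_{n-1})$. Hence
$$X[J\times E^0\times\{\pm\}]\to X(G_{J'};U)$$
is an $L$-equivalence. By descent, its source is the pushout of $X(G_J;U)$ along
$$X(G_J;\{\xi_1\ne0\})\to X(G_{J'};\{\xi_1\ne0\}).$$
This last map is an $L$-equivalence by Step 3. ∎

*Proof of Theorem 5.1.* Fix a map $X_\varnothing\to Y$ with $Y\in\mathrm{Cat}_n^{\mathrm{adj}}$. Let $\mathcal G_E$ be the sheaf on $E$ of its extensions to the $X_{B\times O}$.

Locally a structure is a product $V\times\mathbb R^q$ with $V\subset\mathrm{Gr}$ open, and every section $V\to V\times\mathbb R^q$ is a fibrewise homotopy equivalence. It follows, by looking at stalks, that these sheaves are compatible with pullback along maps of structures, and that each is locally pulled back from $\mathrm{Gr}$.

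By Lemma 5.2, $\mathcal G_{\mathbb R\times E}$ is pulled back from $E$. Restricting to $\theta=0$ shows that it is the pullback of $\mathcal G_E$.

Choose indices such that
$$\mu(\theta)=R_{i_1}(\theta_1)\cdots R_{i_r}(\theta_r)$$
maps $\mathbb R^r$ onto $SO(n)$. Use $\mu$ to make $\mathbb R^r\times E$ a structure. By iteration, $\mathcal G_{\mathbb R^r\times E}$ is the pullback of $\mathcal G_E$.

By Sard's theorem, $\mu$ is a submersion at some point $\theta^0$. So, for each $e\in E$, the map $\mathbb R^r\times E\to\mathrm{Gr}$ has a local section through $(\theta^0,e)$ lying in $\mathbb R^r\times\{e\}$. The sheaf is constant along this section, and hence near $(\theta^0,e)$. Therefore $\mathcal G_E$ is constant near $e$. ∎

## 6. The tangle hypothesis with singularities

*Proof of Theorem 4.1.* Choose a small neighbourhood $V$ of $\ker(\mathrm{pr})$ with star $\{\xi_k>0\}$. Choose $\varepsilon$ as in Step 1 of Lemma 4.5, and constant at that plane. By Lemmas 4.5 and 4.3, the map
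$$X_\varnothing\amalg_{\partial\Delta[1^k]}\Delta[1^k]\to X_{B\times V}$$
is an $L$-equivalence. The cell may be taken to be the given fitted box, since that box is a point of $M$ over the nondegenerate edge of $\Delta^1$.

Let $O$ be an open ball about $1$ in $SO(n)$. Put $E_r=O^r\times V$, mapping to $\mathrm{Gr}$ by $(g_r,\dots,g_1,T)\mapsto g_r\cdots g_1T$. Embed $E_r$ in $E_{r+1}$ by setting $g_{r+1}=1$, and extend $\varepsilon$ compatibly. Each $E_r$ is contractible. So Theorem 5.1, and the compatibility of the sheaves $\mathcal G$ with pullback, show that $X_{B\times E_r}\to X_{B\times E_{r+1}}$ is an $L$-equivalence.

The union $B\times E_\infty\to\mathrm{Gr}$ is a Serre fibration, since a homotopy can be lifted to $SO(n)$ and divided into steps lying in $O$. Its total space is weakly contractible, so $\varepsilon$ is a fibrewise weak equivalence to $\mathcal P$. The pair $(e,\eta)$ is therefore a weakly contractible choice. By compactness of $W\cap Q$, the map
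$$\operatorname*{colim}_rX_{B\times E_r}\to X(\mathbb R^k)$$
is a levelwise equivalence. ∎

Frame $S^{k-1}$ by projecting $\mathrm{pr}$ onto its tangent spaces. Radial projection from a punctured cone is then a morphism of $\mathcal M_n$, with the path given by rescaling.

**Definition 6.1.** A *singularity datum* is a sequence of sheaves of sets
$$\varnothing=F_{-1}\to F_0\to\dots\to F_n$$
on $\mathcal M_n$. Each $F_k$ is obtained from a set of sections $a\in F_{k-1}(S^{k-1},\Lambda_a)$, called *links*, by pushing out the inclusions of cones $\mathbb R^k\setminus0\to\mathbb R^k$ along them. For $k=0$ this adds a set of points.

Concretely, a section of $F_k$ consists of:

- disjoint closed submanifolds $W_a$ of codimension $k$, forming a locally finite family;
- germs along the $W_a$ of morphisms $(p_a,\gamma_a)$ to $\mathbb R^k$, with $p_a^{-1}(0)=W_a$;
- a section of $F_{k-1}$ on the complement that agrees with $p_a^*a$ near each $W_a$.

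This is a framed stratified tangle whose singularities are cones on the given links.

**Theorem 6.2.** *For every singularity datum, $X(F_k)$ is an $n$-fold Segal space with adjoints, with completion $\Pi(F_k)$.*

*Let $\mathcal C\in\mathrm{Cat}_n^{\mathrm{adj}}$, and let $\mathcal Z\colon\Pi(F_{k-1})\to\mathcal C$ be a functor. The space of extensions of $\mathcal Z$ to $\Pi(F_k)$ is the product, over the links $a$, of the spaces of $k$-morphisms of $\mathcal C$ with boundary $\mathcal Z(a)$.*

Here $\mathcal Z(a)$ is the value of $\mathcal Z$ on the boundary of a fitted box. It is a parallel pair of $(k-1)$-morphisms, corresponding to the two hemispheres of the link.

*Proof.* The constructions in Lemma 2.5 and Proposition 2.6 commute with composition by morphisms between absolute objects. They therefore apply simultaneously to all the charts $(p_a,\gamma_a)$. This proves the first assertion.

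A pushout of sheaves of sets along a monomorphism is also a pushout of sheaves of spaces. By Corollary 3.3, $\Pi$ preserves it. The second assertion now follows from Theorem 4.1 for $k\ge1$, and from $X(\mathbb R^0)\simeq\ast$ for $k=0$. ∎

## 7. The main equivalence

We now treat arbitrary categories with adjoints. Their relations are carried by families in which strata collide.

**Theorem 7.1.** *For every $\mathcal C\in\mathrm{Cat}_n^{\mathrm{adj}}$, the counit $X(\mathrm{Lab}_{\mathcal C})\to\mathcal C$ is a levelwise equivalence. Consequently $\mathrm{Lab}$ is fully faithful, and $\Pi$ exhibits $\mathrm{Cat}_n^{\mathrm{adj}}$ as a reflective localization of $\mathrm{Sh}(\mathcal M_n)$.*

Fix a shape $m$. Put $Q=\prod_j[0,m_j]$, with its integer grid, and $Q^+=\prod_j(-\frac14,m_j+\frac14)$. Let $\Lambda_m$ be the union of the projective conormal bundles of the submanifolds
$$\{x\in Q^+:\ x_1,\dots,x_l\in\tfrac12+\mathbb Z\},\qquad 1\le l\le n.$$
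Put $N_m=(Q^+,\Lambda_m)$.

**Lemma 7.2.** *The integer grid defines an $L$-equivalence $\Delta[m]\to X(N_m)$.*

*Proof.* Cover $Q^+$ by the $\frac14$-neighbourhoods of the cells of the grid. By descent and the Segal conditions, we may assume $m\in\{0,1\}^n$.

Suppose the first zero of $m$ is in position $k+1$. Then $\Delta[1^k]\to\Delta[m]$ is an $L$-equivalence by the constancy conditions. Also, $N_m$ is a product with an unstratified box in directions $>k$, and the components of a diagram in those directions are convex choices. So we may assume $m=1^k$. The case $k=0$ is then clear.

We induct on $k$. Up to an unstratified factor, $N_m$ is a box about the vertex of a cone for which $Q$ is fitted. By induction and descent, $\partial\Delta[1^k]$ is $L$-equivalent to $X$ of the union of the $\frac14$-neighbourhoods of the proper faces. Radial isotopies identify this with $X$ of the punctured cone, and $X(N_m)$ with $X$ of the whole cone. Apply Theorem 4.1. ∎

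*Proof of Theorem 7.1.* Put $F=\mathrm{Lab}_{\mathcal C}$. By Lemma 2.4, $X(F)_m\simeq|G|$, where
$$G(P)=\operatorname*{colim}_{(U,\Lambda)}F(U,\Lambda).$$
Here $P\times Q\subset U\subset P\times Q^+$, and the integer grid is admissible for $\Lambda$. Put $G_0(P)=F(P\times N_m)$. By Lemma 7.2, the composite
$$|G_0|\xrightarrow{\ \iota\ }|G|\longrightarrow\mathcal C_m$$
is an equivalence. It therefore suffices to show that $\iota$ has a homotopy section. We construct one by collapsing every diagram onto $\Lambda_m$.

**Step 1: the collapsing family.** Let $\psi_t$ be the flow of the vector field $\frac1{2\pi}\sin(2\pi x)\,\partial_x$. It repels from the integers and attracts to the half-integers. For $t\ge0$ we have $\psi_t'\ge e^{-t}$ everywhere, and $\psi_t'=O(e^{-t})$ on compact sets missing the integers.

Choose a smooth nonincreasing function $T\colon(0,\infty)\to[0,\infty)$ that vanishes on $[1,\infty)$ and tends to $\infty$ at $0$. Let $\sigma_y$ act on the coordinate $x_j$ by $\psi_{(n+1-j)T(y)}$.

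Define a family $\tilde U$ over $P\times\mathbb R$. Its fibre over $y>0$ is $\sigma_y(U)\cap Q^+$, with conormal set $\sigma_y\Lambda$. Its fibre over $y\le0$ is $N_m$. Since $\sigma_y^{-1}(Q^+)$ shrinks to $Q$ as $y\to0$, the total space is open in $P\times\mathbb R\times\mathbb R^n$.

We check that the conormal set is closed at $y=0$. Consider a convergent sequence in it with $y\to0^+$. After passing to a subsequence, its preimages under $\sigma_y$ converge to some $(x,\lambda)\in\Lambda$ with $x\in Q$. Let $l$ be the first index for which $x_l$ is an integer, or $l=n+1$ if there is none. Admissibility says that $\lambda$ does not vanish on $\mathbb R^{l-1}$.

The first $l-1$ coordinates of the images tend to half-integers. The components of the transformed covectors with index $j\ge l$ are $O(e^{(n+1-l)T})$. Some component with $j<l$ is at least a positive constant times $e^{(n+2-l)T}$ in absolute value. So the limiting covector lies in the span of $dx_1,\dots,dx_{l-1}$, and belongs to $\Lambda_m$.

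Thus $\tilde U$ is an object of $\mathcal M_n$, natural in $(P,U,\Lambda)$. The integer grid is admissible for it.

**Step 2: labellings extend uniquely.** We claim that the inclusion $U\to\tilde U$ at $y=1$ induces a levelwise equivalence on $X$.

A gridded diagram in a fibre with $y\le0$ remains a gridded diagram as $y$ increases to a sufficiently small positive value, because transversality and admissibility are open. A partition of unity and (S2) give $X(\tilde U|_{y>0})\simeq X(\tilde U)$.

A diagram in the fibre over $y>0$ is carried to the fibre over $1$ by the maps $\sigma_{y'}\sigma_y^{-1}$, as $y'$ runs from $y$ to $1$. These maps preserve $Q^+$ and have positive diagonal derivatives, so $\gamma$ can be carried along. This proves the claim. Hence $F(\tilde U)\simeq F(U,\Lambda)$.

**Step 3: conclusion.** We obtain a natural map
$$G(P)\simeq\operatorname*{colim}_{(U,\Lambda)}F(\tilde U)\longrightarrow G(P\times\mathbb R).$$
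Its restriction to $y=1$ is the identity, and its restriction to $y=0$ factors through $G_0(P)$. On realizations, the identity of $|G|$ is therefore homotopic to a map that factors through $\iota$. So $\iota$ is an equivalence, and so is $X(F)_m\to\mathcal C_m$.

In particular the counit $\Pi\,\mathrm{Lab}_{\mathcal C}\to\mathcal C$ is an equivalence, which gives the remaining assertions. ∎

**Remark 7.3.** For a manifold $M$ with a bundle surjection $\mathbb R^n\to TM$, put
$$\int_M\mathcal C=\Big|\,P\mapsto\operatorname*{colim}_\Lambda\mathrm{Lab}_{\mathcal C}(P\times M,\Lambda)\Big|.$$
This is the space of $\mathcal C$-labelled diagrams on $M$, in the sense that motivates factorization homology in [AFR, AF1]. Theorem 7.1 says that the same construction on subdivided boxes returns $\mathcal C$.
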